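\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\pr{\mathsf{P}}
\def\ep{\mathsf{E}}

\begin{document}

\title{\bf The optimal rate of Gaussian approximation for the sequential and bivariate empirical processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Koml\'os, Major and Tusn\'ady (1975) approximated the sequential empirical process by a Kiefer process with an error $O(\log^2n)$. Tusn\'ady (1977) obtained the same bound for the empirical process of a uniform sample in the square. The known lower bound is of order $\log n$, and finding the true rate is a long-standing problem. We prove that in both cases the optimal rate is $(\log n)^{3/2}$. For the upper bound, the dyadic cell counts are written as a two-parameter recursive stochastic algorithm, and its residuals are summed as a martingale. For the lower bound, a second recursive algorithm generates a family of probability densities, from which we build a convex Lipschitz functional that detects the skewness of the sample on all scales at once. As consequences, we obtain the exact almost sure order of the best approximation by a Kiefer process and the exact rate of convergence for Lipschitz functionals.

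{\bf Keywords:} empirical process, Kiefer process, Koml\'os--Major--Tusn\'ady approximation, recursive stochastic algorithm, Riesz product

{\bf AMS 2020 subject classifications:} Primary 60F17, 60F15; Secondary 62G30
\end{abstract}

\section{Sequential empirical process}

Let $U_1,U_2,\ldots$ be independent and uniform on $[0,1]$. The sequential empirical process is $\sum_{l\le k}(I\{U_l\le t\}-t)$, regarded as a function of both $k$ and $t$. Its Gaussian counterpart is the Kiefer process $K(k,t)$, the sum of $k$ independent Brownian bridges. A coupling is a construction of both processes on one probability space, and its error up to time $n$ is
\begin{equation}\label{eq:DeltaS}
\Delta_n=\max_{k\le n}\sup_{0\le t\le1}\Big|\sum_{l=1}^k\big(I\{U_l\le t\}-t\big)-K(k,t)\Big|.
\end{equation}

Kiefer \cite{Kiefer} constructed a coupling with $\Delta_n=O(n^{1/3}(\log n)^{2/3})$ a.s. Koml\'os, Major and Tusn\'ady (KMT) \cite{KMT} introduced the dyadic scheme and obtained the following bound. A detailed proof was given by Castelle and Laurent-Bonvalot \cite{CLB}. Throughout, $c$ and $C$ are positive absolute constants which may change from line to line.

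\begin{theorem}\label{th:KMT} (\cite{KMT,CLB})
For every $n\ge2$ there is a coupling such that
\begin{equation}\label{eq:KMT}
\pr\big(\Delta_n>C(\log n+y)\log n\big)\le e^{-y},\qquad y\ge0.
\end{equation}
There is also a coupling of the infinite sequences with $\Delta_n=O(\log^2n)$ a.s.
\end{theorem}

For the single time $k=n$, the optimal error is of order $\log n$; see \cite{KMT,CR,BM}. So the best possible order of $\Delta_n$ lies between $\log n$ and $\log^2n$. The question whether $\log^2n$ can be replaced by $\log n$ has stood since \cite{KMT}. As far as we know, neither order has been improved in the literature.

\section{Bivariate empirical process}

Now let $Z_k=(T_k,U_k)$, $k\le n$, be independent and uniform on $[0,1]^2$. With the coordinatewise order, put
\begin{equation}\label{eq:alpha}
\alpha_n(x)=\sum_{k=1}^n\big(I\{Z_k\le x\}-\pr(Z_k\le x)\big),\qquad x=(x_1,x_2)\in[0,1]^2.
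\end{equation}
Let $\Gamma_n$ be the centered Gaussian field with the same covariance, that is, $\sqrt n$ times a pinned Brownian sheet. The error of a coupling is
\begin{equation}\label{eq:DeltaB}
\Delta_n=\sup_x|\alpha_n(x)-\Gamma_n(x)|.
\end{equation}

\begin{theorem}\label{th:Tus} (\cite{Tusnady,CLB})
For every $n\ge2$ there is a coupling for which the error \eqref{eq:DeltaB} satisfies \eqref{eq:KMT}.
\end{theorem}

The one-dimensional marginals again give a lower bound of order $\log n$. Beck \cite{Beck} proved lower bounds in every dimension, but for boxes in the plane his bound is smaller than $\log n$. Thus the gap is the same as in Section 1.

\medskip
{\em A common setting.} If $T_k=(k-\frac12)/n$ is non-random, then \eqref{eq:alpha} is the sequential empirical process. In that case $\Gamma_n(x)=K(k,x_2)$ with $k=\#\{l:T_l\le x_1\}$, and \eqref{eq:DeltaB} coincides with \eqref{eq:DeltaS}. We call this {\em model S}, and we call the case of uniform $T_k$ {\em model B}. The two models are treated together.

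\section{Optimal approximation through stochastic algorithms}

Zhang \cite{Zhang} obtained Gaussian approximations of elephant random walks by writing the walk as a recursive stochastic algorithm: a linear recursion driven by martingale differences and a residual. The Gaussian process solves the same recursion, so the difference of the two solves it with small inputs. There the accumulated residual is controlled by changing the order of summation, which turns it into a stochastic integral. Our proof of the upper bound has a similar structure, with a pair of dyadic scales in the role of time.

Fix $x$. Let $R_{ij}=R_{ij}(x)=I\times J$ be the dyadic rectangle with sides $2^{-i}$ and $2^{-j}$ that contains $x$, and let $N_{ij}$ be the number of sample points in it. Let $h_I$ equal $1$ on the left half of $I$, $-1$ on the right half, and $0$ elsewhere. Put
$$A_{ij}=\sum_{Z_k\in R_{ij}}h_I(T_k),\qquad B_{ij}=\sum_{Z_k\in R_{ij}}h_J(U_k).$$
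Then, with $0/0=0$,
\begin{equation}\label{eq:SA}
N_{i+1,j+1}=\tfrac12N_{i+1,j}+\tfrac12N_{i,j+1}-\tfrac14N_{ij}\pm\tfrac14(\Delta M_{ij}+r_{ij}),\qquad r_{ij}=\frac{A_{ij}B_{ij}}{N_{ij}},
\end{equation}
where $\Delta M_{ij}=\sum_kh_I(T_k)h_J(U_k)-r_{ij}$ are martingale differences. The Gaussian field satisfies \eqref{eq:SA} with independent normal inputs and no residual.

Each of the roughly $\log^2n$ pairs $(i,j)$ contributes an error of order one, and adding their absolute values gives \eqref{eq:KMT}. However, the residuals also form a martingale after they are regrouped. This leads to our first result.

\begin{theorem}\label{th:upper}
In both models, for every $n\ge2$ there is a coupling such that
$$\pr\Big(\Delta_n>C(\log n+y)\sqrt{\log n}\Big)\le e^{-y},\qquad y\ge0.$$
\end{theorem}

Our second result shows that no coupling does better. In particular, the rate $\log n$ is impossible.

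\begin{theorem}\label{th:lower}
In both models, for every $n\ge2$ and every coupling,
$$\pr\big(\Delta_n\le c(\log n)^{3/2}\big)\le Cn^{-1/2}.$$
\end{theorem}

Together they determine the almost sure order of the best approximation by a Kiefer process.

\begin{corollary}\label{cor:as}
Let $\Delta_n$ be defined by \eqref{eq:DeltaS}.
\begin{itemize}
\item[\rm(i)] There is a coupling of $\{U_k\}$ and $K$ with $\limsup_{n\to\infty}\Delta_n/(\log n)^{3/2}\le C$ a.s.
\item[\rm(ii)] Every coupling satisfies $\liminf_{n\to\infty}\Delta_n/(\log n)^{3/2}\ge c$ a.s.
\end{itemize}
\end{corollary}

By the quantile transformation, (i) extends to samples from any distribution on the line, and (ii) extends to any continuous one.

Theorem \ref{th:lower} is derived from the following statement about Gaussian vectors. Part (b) will make $F$ a Lipschitz functional of the path in the uniform norm. The sum in (c) is, up to a constant factor, the first Edgeworth correction to the expectation of $F$.

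\begin{proposition}\label{prop:skew}
There are absolute constants $q$ and $m_0$ with the following property. For each $m\ge m_0$ there are orthonormal functions $\{u_R;R\in\mathcal R\}$ on $[0,1]^2$, with $\#\mathcal R\le D:=q^{2m}$, and a compact set $\mathcal P\subset\mathbb R^{\mathcal R}$, such that:
\begin{itemize}
\item[\rm(a)] Each $u_R$ is a product of a function of $x_1$ and a function of $x_2$. Both factors are continuous and piecewise linear on $\mathbb R$, vanish outside $(0,1)$, and have integral zero. Also $|u_R|\le CD^{1/2}$ and $|\partial_1u_R|\le CD$.
\item[\rm(b)] $\big\|\sum_R\pi_R\,\partial_1\partial_2u_R\big\|_{L^1}\le C$ for every $\pi\in\mathcal P$.
\item[\rm(c)] Let $F(y)=\max_{\pi\in\mathcal P}\sum_R\pi_R(y_R-1)$ and $\kappa_{RST}=\int u_Ru_Su_T$. If $g$ is a standard normal vector in $\mathbb R^{\mathcal R}$, then
\begin{equation}\label{eq:skew}
\Theta:=\sum_{R,S,T}\kappa_{RST}\,\ep\big[\partial_RF(g)\,(g_Sg_T-I\{S=T\})\big]\ge c\,m^{3/2}.
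\end{equation}
\end{itemize}
\end{proposition}

\begin{remark}
The coupling in Theorem \ref{th:upper} is the dyadic quantile coupling of \cite{KMT,Tusnady,CLB}; what is new is the analysis of its error. Haar expansions and cancellation between quantile errors were used by Rio \cite{Rio94} for function-indexed empirical processes.

That skewness bounds the accuracy of a normal coupling from below is known for real-valued sums; see Rio \cite{Rio11}. Edgeworth expansions for smooth test functions are classical \cite{GH}.

The set $\mathcal P$ is built from Riesz products. The use of such products to pass from $L^2$ to $L^\infty$ lower bounds comes from discrepancy theory and the small ball problem; see Hal\'asz \cite{Halasz} and Bilyk, Lacey and Vagharshakyan \cite{BLV}. An analogous gain of the square root of a logarithm underlies the recent solution of the small ball problem for the Brownian sheet by Bilyk, Neumayer and Ullrich \cite{BNU}. We do not use those results. Our products are recentered by a recursive algorithm, so that a factor at one scale leaves all coarser scales unchanged.
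\end{remark}

\section{Applications to Lipschitz functionals}

Let $\mathcal L$ be the class of measurable functionals $\Psi$ with $|\Psi(f_1)-\Psi(f_2)|\le\sup_x|f_1(x)-f_2(x)|$. In model B it contains the Kolmogorov--Smirnov functional. In model S it contains, up to a factor $2$, the change-point functional $\max_k\sup_t|f(k/n,t)-(k/n)f(1,t)|$.

\begin{corollary}\label{cor:Lip}
In both models the following statements hold for all large $n$.
\begin{itemize}
\item[\rm(i)] For each $0<p<\infty$, the infimum of $(\ep\Delta_n^p)^{1/p}$ over all couplings lies between $c_p(\log n)^{3/2}$ and $C_p(\log n)^{3/2}$.
\item[\rm(ii)] We have
$$c\,\frac{(\log n)^{3/2}}{\sqrt n}\le\sup_{\Psi\in\mathcal L}\Big|\ep\Psi\Big(\frac{\alpha_n}{\sqrt n}\Big)-\ep\Psi\Big(\frac{\Gamma_n}{\sqrt n}\Big)\Big|\le C\,\frac{(\log n)^{3/2}}{\sqrt n}.$$
The lower bound remains true if $\Psi$ is required to be convex.
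\item[\rm(iii)] If $\Psi\in\mathcal L$ and $\Psi(\Gamma_n/\sqrt n)$ has a density bounded by $a$, then
$$\sup_t\big|\pr(\Psi(\alpha_n/\sqrt n)\le t)-\pr(\Psi(\Gamma_n/\sqrt n)\le t)\big|\le C(1+a)\frac{(\log n)^{3/2}}{\sqrt n}.$$
\end{itemize}
\end{corollary}

\section{Proofs}

\subsection{Proof of the upper bound}

We need a standard quantile inequality; see Mason and Zhou \cite{MZ} for a survey. Here $\Phi$ is the standard normal distribution function.

\begin{lemma}\label{lem:quant}
Let $H$ be the distribution function of a sum $S$ of independent centered variables bounded by $1$, and let $\sigma^2=\ep S^2$. Then $|H^{-1}(\Phi(z))-\sigma z|\le C(1+z^2)$ for all real $z$.
\end{lemma}

{\bf Proof.} The Cram\'er--Feller theorem \cite{Feller} gives absolute constants $\sigma_0,c_0$ such that
$$\pr(\pm S>\sigma t)=(1-\Phi(t))\exp\{O((1+t^3)/\sigma)\},\qquad \sigma\ge\sigma_0,\quad 0\le t\le c_0\sigma.$$
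After adjusting $\sigma_0$ and $c_0$, this yields
$$\Phi\big(t-C(1+t^2)/\sigma\big)\le H(\sigma t)\le\Phi\big(t+C(1+t^2)/\sigma\big),\qquad |t|\le c_0\sigma.$$
Taking $t=z\pm C'(1+z^2)/\sigma$ proves the lemma when $\sigma\ge C''(1+|z|)$, for suitable absolute $C'$ and $C''$.

In the remaining case let $s=H^{-1}(\Phi(z))$. Both $\pr(S\ge s)$ and $\pr(S\le s)$ are at least $1-\Phi(|z|)\ge e^{-C(1+z^2)}$. Bernstein's inequality gives $|s|\le C\sigma(1+|z|)+C(1+z^2)\le C(1+z^2)$. Also $\sigma|z|\le C(1+z^2)$. $\Box$

\medskip
{\bf Proof of Theorem \ref{th:upper}.} Let $m=\lfloor\log_2n\rfloor$. In model S the error is monotone in $n$, so we may assume $n=2^m$. Write $\nu(f)=\sum_k(f(Z_k)-\ep f(Z_k))$.

{\em Step 1. The coupling.} Let $\mathcal H$ consist of the functions $h_I\otimes1$, $1\otimes h_J$ and $h_I\otimes h_J$, where $I$ and $J$ are dyadic intervals of level less than $m$. In model S we omit the functions $h_I\otimes1$. For $\varphi\in\mathcal H$ with support $R$, put $\mu_\varphi=n|R|$. Note that $\nu(\varphi)=\sum_k\varphi(Z_k)$.

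Let $s_{jk}=h_J(U_k)$, where $J$ is the interval of level $j$ containing $U_k$. Let $\mathscr G_j$ be generated by all the $T_k$ and all the $s_{lk}$ with $l<j$. Given $\mathscr G_j$, the variables $s_{j1},\ldots,s_{jn}$ are independent symmetric signs.

We expose the sample one variable at a time. In model B we first expose the $\nu(h_I\otimes1)$, by increasing level of $I$, and then all the $T_k$. Next, for $j=0,\ldots,m-1$, we expose in turn:
\begin{itemize}
\item the $\nu(1\otimes h_J)$ with $J$ of level $j$;
\item the $\nu(h_I\otimes h_J)$ with $J$ of level $j$, by increasing level of $I$;
\item all the signs $s_{jk}$.
\end{itemize}
Let $r_\varphi$ and $\sigma_\varphi^2$ be the conditional mean and variance of $\nu(\varphi)$ given the past, and let $N$ be the number of points in the support $R$. For the first two types of functions, $\nu(\varphi)$ is conditionally a sum of $N$ independent signs. So $r_\varphi=0$ and $\sigma_\varphi^2=N$.

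Let $\varphi=h_I\otimes h_J$. The sum $A=\sum_{Z_k\in R}h_I(T_k)$ and the count $N$ are $\mathscr G_j$-measurable. The sum $B=\sum_{Z_k\in R}h_J(U_k)$ is determined by the coefficients already exposed. Given the past, the signs $s_{jk}$ of the points in $R$ are uniformly distributed subject to having sum $B$. Hence the count $(N+A+B+\nu(\varphi))/4$ of the lower left quarter of $R$ is hypergeometric. For $N\ge2$ this gives
\begin{equation}\label{eq:hyper}
r_\varphi=\frac{AB}N,\qquad \sigma_\varphi^2=\frac{(N^2-A^2)(N^2-B^2)}{N^2(N-1)},\qquad |\sigma_\varphi^2-N|\le2+|A|+|B|.
\end{equation}

Let $H_\varphi$ be the conditional distribution function of $\nu(\varphi)$. Together with $\nu(\varphi)$ we expose a new independent uniform variable $V_\varphi$, and we put
$$g_\varphi=\Phi^{-1}\big((1-V_\varphi)H_\varphi(\nu(\varphi)-)+V_\varphi H_\varphi(\nu(\varphi))\big).$$
Then $g_\varphi$ is standard normal and independent of the past, and $\nu(\varphi)=H_\varphi^{-1}(\Phi(g_\varphi))$. A hypergeometric law is the law of a sum of independent Bernoulli variables \cite{VM}. So Lemma \ref{lem:quant} gives
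\begin{equation}\label{eq:zeta}
\nu(\varphi)=r_\varphi+\sigma_\varphi g_\varphi+\zeta_\varphi,\qquad|\zeta_\varphi|\le C(1+g_\varphi^2),\qquad\ep[\zeta_\varphi\mid\text{past}]=0.
\end{equation}

The $g_\varphi$ are independent and $\mathcal H$ is orthogonal. Thus there is a white noise $\xi$ on $[0,1]^2$ with $\xi(\varphi)=|R|^{1/2}g_\varphi$ for $\varphi\in\mathcal H$. Put
$$\gamma(f)=\sqrt n\,\xi\Big(f-\int f\,dx_2\Big)\ \text{ in model S},\qquad\gamma(f)=\sqrt n\,\xi\Big(f-\iint f\Big)\ \text{ in model B}.$$
Then $\gamma(\varphi)=\sqrt{\mu_\varphi}\,g_\varphi$. The field $\gamma(1_{[0,x]})$ is a version of $\Gamma_n$ in model B. In model S, its values at $x=(k/n,t)$ form a Kiefer process. It therefore suffices to bound $\sup_x|(\nu-\gamma)(1_{[0,x]})|$.

Let $L=\log n+y$, so that $m\le2L$. We call an event {\em likely} if its complement has probability at most $Ce^{-3L}$. We shall intersect at most $Cn^3$ likely events and show that the supremum is at most $C\sqrt m\,L$ on the intersection. Replacing $y$ by $y+C$ then gives the theorem.

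Let $\ell$ be the largest integer with $n2^{-\ell}\ge100L$. If $\ell<2$, then $|\alpha_n|\le n\le400L$, and it is likely that $\sup_x|\gamma(1_{[0,x]})|\le C\sqrt{nL}\le CL$. So we assume $\ell\ge2$. We fix one of the at most $n^2$ dyadic squares of side $2^{-\ell}$ and let $x$ range over it.

{\em Step 2. The counts.} Put $\mu_{ij}=n2^{-i-j}$ and $\delta_{ij}=(N_{ij}-\mu_{ij})/\sqrt{\mu_{ij}}$. By Bernstein's inequality, for each pair with $i+j\le\ell$ it is likely that
\begin{equation}\label{eq:counts}
\mu_{ij}/2\le N_{ij}\le2\mu_{ij},\qquad\delta_{ij}^2\le CL.
\end{equation}
Given $\mathscr G_j$, the variable $B_{ij}$ is a sum of $N_{ij}$ independent signs. Hence $\ep[\exp\{B_{ij}^2/(4N_{ij})\}\mid\mathscr G_j]\le\sqrt2$, and for each $i$ it is likely that $\sum_{j<\ell-i}B_{ij}^2/N_{ij}\le CL$.

Since $N_{i,j+1}=(N_{ij}\pm B_{ij})/2$, we have the contracting recursion
$$\delta_{i,j+1}=2^{-1/2}\big(\delta_{ij}\pm B_{ij}/\sqrt{\mu_{ij}}\big).$$
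It follows that $\sum_{j\le\ell-i}\delta_{ij}^2\le C\big(\delta_{i0}^2+\sum_{j<\ell-i}B_{ij}^2/\mu_{ij}\big)\le CL$. Moreover,
$$|A_{ij}|=|2N_{i+1,j}-N_{ij}|\le\sqrt{\mu_{ij}}\,\big(\sqrt2|\delta_{i+1,j}|+|\delta_{ij}|\big).$$
Summing over $i$, we obtain on these likely events
\begin{equation}\label{eq:energy}
\sum_{i+j<\ell}\Big(\delta_{ij}^2+\frac{A_{ij}^2+B_{ij}^2}{\mu_{ij}}\Big)\le CmL.
\end{equation}

{\em Step 3. Reduction to a staircase.} Let $x^-$ be the lower left corner of the fixed square. The binary expansion of $x_1^-$ splits $[0,x_1^-)$ into dyadic intervals $I_i$, at most one of each level $1\le i\le\ell$. The parent of each $I_i$ contains $x_1$. Split $[0,x_2^-)$ into intervals $J_j$ in the same way, and let $S=\bigcup_{i+j\le\ell}I_i\times J_j$.

The set $O=[0,x^-)\setminus S$ has area at most $(\ell+1)2^{-\ell}\le CmL/n$. Both $\nu(1_O)$ and $\gamma(1_O)$ have variance at most $n|O|$. By Bernstein's inequality it is likely that $|\nu(1_O)|+|\gamma(1_O)|\le C\sqrt m\,L$.

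The set $O_x=[0,x]\setminus[0,x^-)$ lies in $R_{\ell0}\cup R_{0\ell}$. So \eqref{eq:counts} gives $|\nu(1_{O_x})|\le CL$ for all $x$ in the square. The increments of $x\mapsto\gamma(1_{O_x})$ have variance at most $n\|x-x'\|_1$. Since $n2^{-\ell}\le200L$, the inequalities of Dudley and Borell show that $\sup_x|\gamma(1_{O_x})|\le CL$ is likely. It remains to bound $(\nu-\gamma)(1_S)$.

{\em Step 4. Three martingales.} Expand $1_S$ in the tensor Haar system. The coefficients $c_\varphi$ are non-random and satisfy $|c_\varphi|\le1$. They vanish unless the support of $\varphi$ is some $R_{ij}(x)$ with $i+j<\ell$, so there are at most $Cm^2$ terms. Both $\nu$ and $\gamma$ vanish on constants, and in model S they vanish on functions of $x_1$. By \eqref{eq:zeta},
$$(\nu-\gamma)(1_S)=\sum_\varphi c_\varphi\zeta_\varphi+\sum_\varphi c_\varphi(\sigma_\varphi-\sqrt{\mu_\varphi})g_\varphi+\sum_{i+j<\ell}c_{ij}\frac{A_{ij}B_{ij}}{N_{ij}}=:M_1+M_2+M_3,$$
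where $c_{ij}$ is the coefficient of $h_I\otimes h_J$ for $I\times J=R_{ij}$.

By \eqref{eq:zeta}, $\ep[e^{t\zeta_\varphi}\mid\text{past}]\le e^{Ct^2}$ for $|t|\le c$. Hence it is likely that $|M_1|\le C(m\sqrt L+L)\le C\sqrt m\,L$.

For $M_2$ and $M_3$ we use the following fact. Let $M$ be a sum of successively independent standard normal variables or symmetric signs with predictable weights, and let $V$ be the sum of the squared weights. Then $\ep e^{tM-t^2V/2}\le1$, and so
\begin{equation}\label{eq:subg}
\pr\big(|M|>\sqrt{6vL},\ V\le v\big)\le2e^{-3L}.
\end{equation}
If $\varphi$ has support $R_{ij}$, then \eqref{eq:hyper} gives
$$|\sigma_\varphi-\sqrt{\mu_\varphi}|\le\frac{|\sigma_\varphi^2-\mu_{ij}|}{\sqrt{\mu_{ij}}}\le|\delta_{ij}|+\frac{2+|A_{ij}|+|B_{ij}|}{\sqrt{\mu_{ij}}}.$$
So for $M_2$ we have $V\le CmL$ on the events of Step 2.

In $M_3$ we substitute $B_{ij}=\sum_{Z_k\in R_{ij}}s_{jk}$ and change the order of summation:
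$$M_3=\sum_j\sum_kw_{jk}s_{jk},\qquad w_{jk}=\sum_{i<\ell-j}c_{ij}\frac{A_{ij}}{N_{ij}}I\{Z_k\in R_{ij}\}.$$
The weights $w_{jk}$ are $\mathscr G_j$-measurable. For fixed $j$ the rectangles $R_{ij}$ are nested, so \eqref{eq:counts} gives
$$\sum_kw_{jk}^2\le\sum_{i,i'}\frac{|A_{ij}A_{i'j}|}{N_{i\wedge i',j}}\le2\sum_{i,i'}2^{-|i-i'|/2}\frac{|A_{ij}|}{\sqrt{\mu_{ij}}}\frac{|A_{i'j}|}{\sqrt{\mu_{i'j}}}\le C\sum_i\frac{A_{ij}^2}{\mu_{ij}}.$$
By \eqref{eq:energy}, again $V\le CmL$. Now \eqref{eq:subg} shows that, after intersecting with two more likely events, $|M_2|+|M_3|\le C\sqrt m\,L$. $\Box$

\subsection{Proof of the skewness estimate}

In this subsection $q$ is a large multiple of $360$, to be fixed at the end. The constants $C$ do not depend on $q$, and $m$ is large in terms of $q$. A {\em cell of level $(i,j)$} is a product of $q$-adic intervals of lengths $q^{-i}$ and $q^{-j}$. These cells generate a $\sigma$-field $\mathscr F_{ij}$ on the square. Integrals are taken with respect to Lebesgue measure. We write $\|X\|_*=\inf\{a>0:\ep e^{|X|/a}\le2\}$.

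\begin{lemma}\label{lem:max}
Let $\zeta_{ij}(x)$, $0\le i,j<m$, be non-negative random functions which are constant on cells of level $(m,m)$ and satisfy $\|\zeta_{ij}(x)\|_*\le a$. Suppose that they can be split into three classes, each consisting of independent functions. If $m\ge\log q$, then
$\ep\max_x\sum_{i,j}\zeta_{ij}(x)\le9am^2$.
\end{lemma}

{\bf Proof.} Let $X$ be the maximum over $x$ of the sum over one class. Then $e^{\ep X/a}\le\ep e^{X/a}\le q^{2m}2^{m^2}\le e^{3m^2}$. $\Box$

\medskip
{\bf Proof of Proposition \ref{prop:skew}.}

{\em Step 1. The functions $u_R$.} A tent of height $w$ is a translate of $\operatorname{sign}(w)(|w|-|t|)^+$. Let $f_1$ consist of five adjacent tents of heights $-1,-1,2,-1,-1$. Let $f_2$ consist of four adjacent tents of heights $1,-1,-1,1$. Their supports have lengths $12$ and $8$. Both are orthogonal to $1$ and $t$, so their second moments do not change under translation. Direct calculation gives
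$$\int t^2f_1=-66,\qquad\int t^2f_2=16,\qquad\int f_1^3=6,\qquad\int f_2^3=0.$$
Place $8$ copies of $f_1$ and $33$ copies of $f_2$ side by side; the total length is $360$. Rescale to $[0,1]$ and normalize in $L^2$. The resulting function $u$ is orthogonal to all polynomials of degree at most two, and $\int u^3>0$. Also $u'=\lambda h$ on $[0,1]$, where $\lambda>0$ is an absolute constant. The function $h$ takes the values $\pm1$, has mean zero, and is constant on the $q$-adic intervals of length $1/q$.

Extend $h$ periodically, and put $\varepsilon_i(x)=h(q^ix_1)$ and $\eta_j(x)=h(q^jx_2)$. For a $q$-adic interval $I$ let $u_I(t)=|I|^{-1/2}u((t-\inf I)/|I|)$. Let $\mathcal R$ be the set of cells of all levels $(i,j)$ with $0\le i,j<m$, and let $u_{I\times J}=u_I\otimes u_J$. For $R$ of level $(i,j)$,
\begin{equation}\label{eq:du}
\partial_1\partial_2u_R=\lambda^2|R|^{-3/2}\varepsilon_i\eta_j1_R.
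\end{equation}
If $I\subsetneq I'$, then $u_{I'}$ is affine on $I$. Hence the $u_R$ are orthonormal, and (a) holds.

For the same reason, $\int u_Iu_{I'}u_{I''}=0$ unless the three intervals are nested and the smallest occurs at least twice. Any two subsets of size two of a set of size three intersect. So if $\kappa_{RST}\ne0$, one of $R,S,T$ is contained in the other two.

{\em Step 2. The set $\mathcal P$.} For an array $(z_R)_{R\in\mathcal R}$, let $z_{ij}(x)$ denote $z_R$ for the cell $R\ni x$ of level $(i,j)$. Put
$$p_0=1-\Phi(2),\qquad\beta=\sqrt{p_0/(8m)}\le1/8.$$
Given $\theta\in[0,1]^{\mathcal R}$, we run the following recursive algorithm with step size $\beta$ at each point $x$. It starts from $a_{i0}=b_{0j}=0$, and
\begin{equation}\label{eq:ab}
\begin{aligned}
a_{i,j+1}&=a_{ij}+\beta\theta_{ij}(1-a_{ij}^2)(\eta_j-b_{ij}),\\
b_{i+1,j}&=b_{ij}+\beta\theta_{ij}(1-b_{ij}^2)(\varepsilon_i-a_{ij}).
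\end{aligned}
\end{equation}
By induction, $a_{ij}$ and $b_{ij}$ are $\mathscr F_{ij}$-measurable and lie in $(-1,1)$. Define
$$w_{ij}=1+\beta\theta_{ij}(\varepsilon_i-a_{ij})(\eta_j-b_{ij}),\qquad\psi_{ij}=\prod_{k<i,\ l<j}w_{kl},\qquad\psi=\psi_{mm}.$$
Since $(1+a\varepsilon)(\varepsilon-a)=(1-a^2)\varepsilon$ for $\varepsilon=\pm1$, we have $(1+a_{ij}\varepsilon_i)w_{ij}=1+a_{i,j+1}\varepsilon_i$. The same holds for $b$. Therefore
\begin{equation}\label{eq:psi}
\psi_{i+1,j}=\psi_{ij}(1+a_{ij}\varepsilon_i),\qquad\psi_{i,j+1}=\psi_{ij}(1+b_{ij}\eta_j).
\end{equation}
Thus $\psi$ is a positive probability density, and its average over each cell of level $(i,j)$ is $\psi_{ij}$. With $v_{ij}=(1-a_{ij}^2)(1-b_{ij}^2)$, the same identity gives
\begin{equation}\label{eq:mixed}
\psi_{i+1,j+1}-\psi_{i+1,j}-\psi_{i,j+1}+\psi_{ij}=\psi_{ij}(a_{ij}b_{ij}+\beta\theta_{ij}v_{ij})\,\varepsilon_i\eta_j.
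\end{equation}

For $R$ of level $(i,j)$ put $\pi_R(\theta)=|R|^{1/2}\int_R\psi\,\varepsilon_i\eta_j$, and let $\mathcal P=\{\pi(\theta):\theta\in[0,1]^{\mathcal R}\}$. This set is compact. Summing \eqref{eq:mixed} over $i,j$ and using \eqref{eq:du}, we get
$$\sum_R\pi_R\,\partial_1\partial_2u_R=\lambda^2(\psi-1).$$
This proves (b).

Under the measure $\psi\,dx$, the conditional mean of $\eta_j$ given $\mathscr F_{ij}$ is $b_{ij}$. So $j\mapsto a_{ij}$ is a martingale whose increments have variance at most $\beta^2$. The same is true of $i\mapsto b_{ij}$. Hence, for every $\theta$,
\begin{equation}\label{eq:absmall}
\int\psi\,(a_{ij}^2+b_{ij}^2)\le2\beta^2m=p_0/4.
\end{equation}

{\em Step 3. A formula for $\Theta$.} The expectation in \eqref{eq:skew} is the derivative $\partial_R\partial_S\partial_T$ of $y\mapsto\ep F(y+g)$ at $0$. So it is symmetric in $R,S,T$, and by Step 1 we may put the smallest cell first. For $S,T\supset R$ let $k(R,S,T)$ be the number of entries of the triple that equal $R$. Define
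$$Q_R=|R|^{1/2}\sum_{S,T\supset R}\frac3{k(R,S,T)}\,\kappa_{RST}\,(g_Sg_T-I\{S=T\}).$$
Then $\Theta=\ep X$, where $X=\sum_R|R|^{-1/2}\partial_RF(g)Q_R$.

We have $|R|^{1/2}|\kappa_{RST}|\le C|R|(|S||T|)^{-1/2}$. Sorting $S$ and $T$ by their levels, we can write
\begin{equation}\label{eq:Qe}
Q_{ij}=\sum_eq^{-|e|/2}Q_{ij}^e,\qquad Q_{ij}^e=c_{ij}^e\big(g_{i-s,j-t}\,g_{i-s',j-t'}-I\{(s,t)=(s',t')\}\big).
\end{equation}
Here $e=(s,t,s',t')$ has non-negative integer entries with sum $|e|$. The function $c_{ij}^e$ is non-random, $\mathscr F_{ij}$-measurable and bounded by $C$. Terms with a negative index are zero. In particular $\|Q_{ij}^e(x)\|_*\le C$, and
$$Q_{ij}^0=\kappa_0(g_{ij}^2-1),\qquad\kappa_0=\Big(\int u^3\Big)^2>0.$$

For fixed $e$, the function $Q_{ij}^e$ uses Gaussian variables from at most two levels. It shares a level with $Q_{i'j'}^e$ for at most two other pairs $(i',j')$. Hence these functions split into three independent classes, and Lemma \ref{lem:max} gives
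\begin{equation}\label{eq:Qprime}
\ep\max_x\sum_{i,j}|Q_{ij}-Q_{ij}^0|\le Cq^{-1/2}m^2.
\end{equation}

The convex function $F$ is almost surely differentiable at $g$. Its gradient there is $\pi(\theta)$, where $\theta$ is any maximizer of
$$\Lambda(\theta)=\sum_R\pi_R(\theta)(g_R-1)=\sum_{k,l}q^{-(k+l)/2}\int\psi_{k+1,l+1}\,\varepsilon_k\eta_l\,(g_{kl}-1).$$
Fix such a maximizer. By \eqref{eq:mixed},
\begin{equation}\label{eq:X}
X=\sum_{i,j}\int\psi\,\varepsilon_i\eta_jQ_{ij}=\beta\sum_{i,j}\int\psi\,\theta_{ij}v_{ij}Q_{ij}+\sum_{i,j}\int\psi\,a_{ij}b_{ij}Q_{ij}=:\beta X_1+X_2.
\end{equation}
We shall bound $X_1$ and $X_2$ by explicit functions of $g$ which do not involve the maximizer. The expectations below refer to those bounds.

{\em Step 4. The main term.} Let $S$ be a cell of level $(i,j)$, and write $\partial=\partial/\partial\theta_S$. The value $\psi_{k+1,l+1}(x)$ depends on $\theta_S$ only if $x\in S$, $k\ge i$ and $l\ge j$. By \eqref{eq:ab},
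$$\max\{|\partial a_{k,l+1}|,|\partial b_{k+1,l}|\}\le(1+5\beta)\max\{|\partial a_{kl}|,|\partial b_{kl}|\}+2\beta I\{(k,l)=(i,j)\}.$$
So $\partial a_{kl}$ and $\partial b_{kl}$ vanish for $k+l\le i+j$, and otherwise they are bounded by $\beta2^{k+l-i-j}$.

By \eqref{eq:psi}, $\psi_{i+s+1,j+t+1}/\psi_{ij}$ is a product of $r=s+t+2$ factors of the form $1+a\varepsilon$ or $1+b\eta$. Each factor lies in $(0,2)$. Consequently,
$$|\partial\psi_{i+s+1,j+t+1}|\le r2^{r-1}\cdot\beta2^r\,\psi_{ij}1_S\le64\,\beta\,8^{s+t}\psi_{ij}1_S.$$
The derivative of the term $(k,l)=(i,j)$ of $\Lambda$ is read off from \eqref{eq:mixed}. We conclude that
$$\partial\Lambda=\beta|S|^{1/2}\Big(\int_S\psi\Big)\big(v_S(g_S-1)+\rho_S\big),$$
where
$$|\rho_S|\le\bar\rho_S:=64\sum_{(s,t)\ne(0,0)}\Big(\frac8{\sqrt q}\Big)^{s+t}\frac1{|S|}\int_S|g_{i+s,j+t}-1|.$$
The sum is over $0\le s<m-i$ and $0\le t<m-j$. Applying Lemma \ref{lem:max} for each $(s,t)$, we get
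\begin{equation}\label{eq:rho}
\ep\max_x\sum_{i,j}\bar\rho_{ij}\le Cq^{-1/2}m^2.
\end{equation}

Let $z=v_S(g_S-1)+\rho_S$. At a maximizer, $\theta_S=1$ if $z>0$ and $\theta_S=0$ if $z<0$. Thus $\theta_Sz=z^+$. Since $g_S^2-1\ge2(g_S-1)$,
\begin{align*}
\theta_Sv_S(g_S^2-1)&\ge2z^+-2|\rho_S|\ge2v_S(g_S-1)^+-4\bar\rho_S\\
&\ge2\big(I\{g_S>2\}-a_S^2-b_S^2\big)-4\bar\rho_S.
\end{align*}
Integrating against the probability density $\psi$ and using \eqref{eq:absmall}, we obtain
$$X_1\ge2\kappa_0\Big(\min_x\sum_{i,j}I\{g_{ij}>2\}-\frac{p_0m^2}4\Big)-4\kappa_0\max_x\sum_{i,j}\bar\rho_{ij}-\max_x\sum_{i,j}|Q_{ij}-Q_{ij}^0|.$$
For each $x$, the sum $\sum_{i,j}I\{g_{ij}(x)>2\}$ is binomial with parameters $m^2$ and $p_0$. There are at most $q^{2m}$ different such sums. By Hoeffding's inequality, their minimum has expectation at least $p_0m^2-m\sqrt{m\log q}$. Together with \eqref{eq:Qprime} and \eqref{eq:rho}, this gives for large $m$
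\begin{equation}\label{eq:X1}
\ep X_1\ge(\kappa_0p_0-Cq^{-1/2})\,m^2.
\end{equation}

{\em Step 5. The term $X_2$.} Bounding $X_2$ term by term would give only $O(m^2)$. We need a small multiple of $\beta m^2$, uniformly in $\theta$.

Let $Q$ be $\mathscr F_{ij}$-measurable and let $1\le p\le i\wedge j$. On each cell $S$ of level $(i-p,j-p)$ define the cut norm
$$\square_pQ=\sup_{|f_1|,|f_2|\le1}\frac1{|S|}\Big|\int_Sf_1(x_1)f_2(x_2)Q(x)\,dx\Big|.$$
This is an $\mathscr F_{i-p,j-p}$-measurable function. We claim that for every $\theta$,
\begin{equation}\label{eq:cross}
\Big|\int\psi\,a_{ij}b_{ij}Q\Big|\le C\beta\sum_{p=1}^{i\wedge j}16^p\int\psi\,\square_pQ.
\end{equation}

For $1\le p\le(i\wedge j)+1$ put
$$\psi^{(p)}=\frac{\psi_{i+1,j+1-p}\,\psi_{i+1-p,j+1}}{\psi_{i+1-p,j+1-p}},\qquad t_p=\int\psi^{(p)}\varepsilon_i\eta_jQ.$$
Thus $\psi^{(p)}$ is the product of the $w_{kl}$ over $k\le i$ and $l\le j$, with the corner $\{k>i-p,\ l>j-p\}$ removed. By \eqref{eq:psi}, $t_1=\int\psi\,a_{ij}b_{ij}Q$.

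The last term of the sequence vanishes. Indeed, if $i\le j$, then $\psi^{(i+1)}\varepsilon_iQ=\psi_{i+1,j-i}\,\varepsilon_iQ$ is $\mathscr F_{i+1,j}$-measurable, hence orthogonal to $\eta_j$. The case $j\le i$ is symmetric.

For $p\le i\wedge j$ we have
$$\psi^{(p)}-\psi^{(p+1)}=\psi_{i-p,j-p}\,P_1P_2\,\big[(W_1-1)W_2+(W_2-1)\big],$$
where
$$P_1=\frac{\psi_{i+1,j-p}}{\psi_{i-p,j-p}},\quad P_2=\frac{\psi_{i-p,j+1}}{\psi_{i-p,j-p}},\quad W_1=\prod_{i-p<k\le i}w_{k,j-p},\quad W_2=\prod_{j-p\le l\le j}w_{i-p,l}.$$
Split a cell of level $(i-p,j-p)$ into four product sets according to the values of $\varepsilon_{i-p}$ and $\eta_{j-p}$. On each of these sets $\psi_{i-p,j-p}$ is constant, $P_1$ and $W_1$ are functions of $x_1$ alone, and $P_2$ and $W_2$ are functions of $x_2$ alone. By \eqref{eq:psi} and $|w_{kl}-1|\le4\beta$, these four functions lie in $[0,2^{p+1}]$, and
$$|W_1-1|,\ |W_2-1|\le(1+4\beta)^{p+1}-1\le4\beta\,2^{p+1}.$$
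Therefore
$$|t_p-t_{p+1}|\le C\beta16^p\int\psi_{i-p,j-p}\,\square_pQ=C\beta16^p\int\psi\,\square_pQ.$$
Summing over $p$ proves \eqref{eq:cross}.

Next we estimate the cut norms of the terms in \eqref{eq:Qe}. The cut norm is at most the average of the absolute value, so $\|\square_pQ_{ij}^e(x)\|_*\le C$ in all cases.

Suppose that $|e|\le p/2$, and let $H=q^p$. The supremum defining $\square_pQ_{ij}^e$ is a maximum over $4^H$ pairs of sign vectors. Fix one pair. Divide $S$ into its subcells of level $(i-s\vee s',\,j-t\vee t')$. There are at least $q^{2p-|e|}\ge H^{3/2}$ of them. The averages of $f_1f_2Q_{ij}^e$ over these subcells are independent and centered, and their $\|\cdot\|_*$-norms are at most $C$. Bernstein's inequality and a union bound give
$$\pr\big(\square_pQ_{ij}^e(x)>zH^{-1/4}\big)\le2\cdot4^He^{-cHz},\qquad z\ge1.$$
Hence $\|\square_pQ_{ij}^e(x)\|_*\le Cq^{-p/4}$ in this case. Combining the two cases, for all $e$ and $p$,
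$$q^{-|e|/2}\|\square_pQ_{ij}^e(x)\|_*\le Cq^{-|e|/4-p/8}.$$
By \eqref{eq:cross}, \eqref{eq:Qe} and Lemma \ref{lem:max}, for large $q$,
\begin{equation}\label{eq:X2}
\ep|X_2|\le C\beta\sum_{p\ge1}\sum_e16^pq^{-|e|/2}\,\ep\max_x\sum_{i,j\ge p}\square_pQ_{ij}^e\le Cq^{-1/8}\beta m^2.
\end{equation}

Finally, \eqref{eq:X}, \eqref{eq:X1} and \eqref{eq:X2} give $\Theta\ge(\kappa_0p_0-Cq^{-1/8})\beta m^2$. Fix $q$ so large that the bracket is at least $\kappa_0p_0/2$. Since $\beta m^2=\sqrt{p_0/8}\,m^{3/2}$, part (c) follows. $\Box$

\subsection{Proof of the lower bound}

{\bf Proof of Theorem \ref{th:lower}.} We may assume that $n$ is large. Put
$$M=\lceil n^{3/4}\rceil,\qquad\tau=\sqrt{M/n},\qquad m=\Big\lfloor\frac{\log n}{96\log q}\Big\rfloor,$$
and apply Proposition \ref{prop:skew}. Then $D\le n^{1/48}$, so $\tau D^6\le2$. We cut the square into $M$ vertical strips and apply a smoothed version of $F$ on each strip.

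{\em Step 1. The test statistics.} For $0\le r<M$ and a bounded function $f$ on the square, define $\mathbf Y_r(f)\in\mathbb R^{\mathcal R}$ by
$$\mathbf Y_r(f)_R=\tau\int\partial_1\partial_2u_R(x)\,f\Big(\frac{r+x_1}M,x_2\Big)\,dx.$$
Let $Y_r=\mathbf Y_r(\alpha_n)$ and $Y_r'=\mathbf Y_r(\Gamma_n)$. Since $u_R(z)=\int_{x\ge z}\partial_1\partial_2u_R$, part (a) gives
$$Y_r=\sum_{k=1}^nX_{k,r},\qquad X_{k,r}=\tau\big(u_R(MT_k-r,U_k)\big)_{R\in\mathcal R}.$$
The summands are independent and centered. For each $k$, at most one of the $X_{k,r}$ is non-zero. The Gaussian vectors $Y_r'$ have the same joint covariance as the $Y_r$, so they are independent.

Fix $r$ and drop it from the notation. We have $|X_k|\le C\tau D$ and $\sum_k\pr(X_k\ne0)\le2\tau^{-2}$. Hence
\begin{equation}\label{eq:mom}
\sum_k\ep|X_k|^3\le C\tau D^3,\qquad\sum_k\ep|X_k|^4\le C\tau^2D^4.
\end{equation}
Let $\Sigma$ be the covariance matrix of $Y$. Then
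\begin{equation}\label{eq:Riemann}
\Sigma_{RS}=I\{R=S\}+O(\tau^2D^2),\qquad\sum_k\ep[(X_k)_R(X_k)_S(X_k)_T]=\tau\big(\kappa_{RST}+O(\tau^2D^2)\big).
\end{equation}
In model B these hold without error terms. In model S the integrals in $x_1$ are replaced by Riemann sums of mesh $\tau^2$, and the errors are bounded by (a).

By \eqref{eq:Riemann}, $2\,\mathrm{Id}-\Sigma\ge\frac12\mathrm{Id}$ for large $n$. Let $W$ be an independent centered normal vector with covariance $2\,\mathrm{Id}-\Sigma$, and define
$$G(y)=G_r(y)=\ep F\big((y+W)/\sqrt2\big).$$
By (b), $|\pi\cdot\mathbf Y(f)|\le C\tau\sup|f|$ for all $\pi\in\mathcal P$. Therefore
\begin{equation}\label{eq:Lip}
|G(\mathbf Y(f_1))-G(\mathbf Y(f_2))|\le C\tau\sup|f_1-f_2|.
\end{equation}
Part (b) also gives $\|\sum_R\pi_Ru_R\|_\infty\le C$. By orthonormality, $|\pi|\le C$, so $F$ is $C$-Lipschitz in the Euclidean norm. Differentiating the density of $W$ shows that the derivatives $\nabla^pG$, $1\le p\le6$, are bounded by $C$ as multilinear forms. These bounds do not depend on the dimension.

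{\em Step 2. The difference of the means.} Let $X_k'$ be centered normal vectors with the same covariances as the $X_k$, independent of each other and of the sample. Their sum has the law of $Y'$. Also $\ep|X_k'|\le C\tau D$, and $\ep|X_k'|^p\le C\ep|X_k|^p$ for $p=3,4$.

We use Lindeberg's replacement method. Put $V_k=\sum_{l<k}X_l+\sum_{l>k}X_l'$. Taylor's formula and \eqref{eq:mom} give
$$\ep G(Y)-\ep G(Y')=\frac16\sum_k\big\langle\ep\nabla^3G(V_k),\ep X_k^{\otimes3}\big\rangle+O(\tau^2D^4).$$
For a unit vector $v$, apply the same replacement to the function $\nabla^3G(\cdot)[v,v,v]$, and then insert the missing summand $X_k'$. This gives
$$\big|\ep\nabla^3G(V_k)[v,v,v]-\ep\nabla^3G(Y')[v,v,v]\big|\le C\sum_l\ep|X_l|^3+C\ep|X_k'|\le C\tau D^3.$$
By \eqref{eq:mom} and \eqref{eq:Riemann}, it follows that
$$\ep G(Y)-\ep G(Y')=\frac\tau6\sum_{R,S,T}\kappa_{RST}\,\ep\,\partial_R\partial_S\partial_TG(Y')+O(\tau^2D^6).$$
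The vector $g=(Y'+W)/\sqrt2$ is standard normal, and $\ep G(y+Y')=\ep F(y/\sqrt2+g)$. So the last sum equals $2^{-3/2}\Theta$. Since $\tau D^6\le2$, part (c) yields, for every $r$ and all large $n$,
\begin{equation}\label{eq:gap}
\ep G_r(Y_r)-\ep G_r(Y_r')\ge c\,\tau(\log n)^{3/2}.
\end{equation}

{\em Step 3. Averaging over the strips.} Put $\bar G=M^{-1}\sum_rG_r(Y_r)$ and $\bar G'=M^{-1}\sum_rG_r(Y_r')$. Resampling one point $Z_k$ changes at most two of the $Y_r$. By \eqref{eq:Lip}, it changes $\bar G$ by at most $C\tau/M$. The Efron--Stein inequality then bounds the variance of $\bar G$ by $Cn\tau^2/M^2=C/M$.

The $Y_r'$ are independent and have covariance at most $2\,\mathrm{Id}$. By the Gaussian Poincar\'e inequality, the variance of $\bar G'$ is also at most $C/M$.

By Chebyshev's inequality, both $\bar G$ and $\bar G'$ are within $\tau$ of their means, outside an event of probability at most $C/(M\tau^2)\le Cn^{-1/2}$. This bound uses only the two marginal laws, so it holds for every coupling. Outside the exceptional event, \eqref{eq:Lip} and \eqref{eq:gap} give
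$$C\tau\Delta_n\ge\bar G-\bar G'\ge c\,\tau(\log n)^{3/2}-2\tau.$$
This proves the theorem. $\Box$

\subsection{Proofs of the corollaries}

{\bf Proof of Corollary \ref{cor:as}.} For (i), divide the time axis into consecutive blocks of lengths $n_s=2^{2^s}$, $s\ge1$. Apply Theorem \ref{th:upper} independently on each block, with $y=\log n_s$. By the Borel--Cantelli lemma, almost surely the error on block $s$ is at most $C2^{3s/2}$ for all large $s$. If $n$ lies in block $s$, then $\log_2n\ge2^{s-1}$. Also $\Delta_n$ is at most the sum of the first $s$ block errors, which is $C2^{3s/2}+O(1)$. This proves (i).

For (ii), apply Theorem \ref{th:lower} along $n=2^s$. The Borel--Cantelli lemma and the monotonicity of $\Delta_n$ finish the proof. $\Box$

\medskip
{\bf Proof of Corollary \ref{cor:Lip}.} Part (i) follows from Theorem \ref{th:lower} and from integrating the tail bound in Theorem \ref{th:upper}. The upper bound in (ii) follows from (i) with $p=1$.

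For the lower bound in (ii), take $\Psi(f)=G_0(\mathbf Y_0(\sqrt nf))/(C\tau\sqrt n)$, with the constant $C$ of \eqref{eq:Lip}. This functional is convex and belongs to $\mathcal L$, and \eqref{eq:gap} gives the bound.

For (iii), Theorem \ref{th:upper} with $y=\log n$ gives $\pr(\Delta_n/\sqrt n>\delta)\le1/n$, where $\delta=Cn^{-1/2}(\log n)^{3/2}$. So the two distribution functions differ by at most $a\delta+1/n$. $\Box$

\end{document}
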